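\documentclass[10pt]{article}

\usepackage{amssymb,amsthm,amsmath}

\newcommand{\p}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}

\title{On the spectral radius of non-symmetric random Toeplitz matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a strong law of large numbers for the spectral radius of a Toeplitz matrix whose $2n-1$ diagonals are i.i.d.\ with mean zero and variance one. The radius is asymptotic to $K\sqrt{n\log n}$, where $K=0.8288\ldots$, and so is the operator norm. We also count the eigenvalues near this edge. If the distribution function of the entries is H\"older continuous, the count holds in the whole disc of radius $K\sqrt{n\log n}$, and the rescaled spectrum converges to a disc.
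\end{abstract}

\section{Introduction}

Let $(X_k)_{k\in\Z}$ be i.i.d.\ real random variables with $\E X_0=0$ and $\E X_0^2=1$, and let
\begin{displaymath}
T_n=\left[
\begin{array}{ccccc}
X_0 & X_{-1} & X_{-2} & \ldots & X_{-(n-1)}\\
X_1 & X_0 & X_{-1} & & \vdots\\
X_2 & X_1 & X_0 & \ddots & X_{-2}\\
\vdots & & \ddots & \ddots & X_{-1}\\
X_{n-1} & \ldots & X_2 & X_1 & X_0
\end{array}
\right]=[X_{s-t}]_{0\le s,t<n}.
\end{displaymath}
We write $\rho(T_n)$ for the largest modulus of an eigenvalue of $T_n$ and put $a_n=\sqrt{n\log n}$.

For the symmetric matrices $[X_{|s-t|}]$, the size of the largest eigenvalue was left open by Bryc, Dembo and Jiang \cite[Remark 1.3]{BDJ}. Meckes \cite{M} found that it is of order $a_n$ for subgaussian entries, and Adamczak \cite{A} obtained this order almost surely under finite variance. Assuming a moment of order greater than two, Sen and Vir\'ag \cite{SV} proved that the largest eigenvalue divided by $\sqrt2a_n$ converges to
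\begin{equation}\label{defK}
K=\sup\big\{\|f*f\|_2\colon f\in L_2[0,1],\ \|f\|_2=1\big\}=0.8288\ldots,
\end{equation}
the square of the $2\to4$ norm of the sine kernel. Onatski \cite{O} extended their analysis to the operator norm of non-symmetric and rectangular matrices. The limit of $\|T_n\|/a_n$ is again $K$. The convergence of $n^{-1/2}T_n$ in $*$-moments is also known, see e.g.\ \cite{BV}.

These results bound $\rho(T_n)$ only from above. Toeplitz matrices can be very far from normal \cite{RT}. For instance, the strictly lower triangular part of $T_n$ has norm of order $a_n$ and is nilpotent. For a matrix with $n^2$ i.i.d.\ centered entries having a finite fourth moment, the spectral radius is asymptotically half of the norm (see \cite{BCG} and the references there). To our knowledge, not even the order of magnitude of $\rho(T_n)$ has been determined before.

\paragraph{}
We settle this problem, with no assumption beyond the two moments. We show that
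\begin{equation}\label{main}
\lim_{n\to\infty}\frac{\rho(T_n)}{\sqrt{n\log n}}=K,\qquad
\lim_{n\to\infty}\frac{\rho(T_n)}{\|T_n\|}=1\quad{\rm a.s.}
\end{equation}
(Corollary \ref{radius} in Section \ref{sec_general}).

We deduce (\ref{main}) from a count of the eigenvalues. Let $\mathcal N_n(U)$ be the number of eigenvalues of $T_n/a_n$ in an open set $U\subset\C$, and let $u=\inf_{z\in U}|z|$. Then
\begin{equation}\label{count}
\mathcal N_n(U)=n^{1-u^2/K^2+o(1)}\quad{\rm a.s.}
\end{equation}
whenever $\kappa\le u<K$, where $\kappa<K$ is an absolute constant (Theorem \ref{edge}, Section \ref{sec_general}).

\paragraph{}
If the distribution function of $X_0$ is H\"older continuous, e.g.\ if $X_0$ has a bounded density, we prove (\ref{count}) for all $u<K$. The spectrum of $T_n/a_n$ then converges in the Hausdorff distance to the disc $\{|z|\le K\}$ (Theorem \ref{disc}, Section \ref{sec_holder}).

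\paragraph{}
From \cite{SV} we take the embedding of $T_n$ into a circulant matrix, the grouping of large values of the symbol into clusters, and the way in which $K$ arises. Together they give the upper bounds. The reduction to clusters in \cite{SV} is accurate enough for singular values, but an error which is merely small in norm can move the eigenvalues of a large non-normal matrix arbitrarily far. Our main tool is a comparison theorem for the eigenvalues themselves. It separates only the highest clusters from the rest of the matrix, and the error it makes is a fixed negative power of $n$. Near the edge the number of these clusters is an arbitrarily small power of $n$, so their eigenvalues survive.

\paragraph{}
Section \ref{sec_det} is deterministic and contains the comparison theorem. In Section \ref{sec_random} we first describe the peaks of the random symbol and then prove the limit theorems.

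\paragraph{}
Eigenvalues are counted with algebraic multiplicity, $B(z,r)$ is an open disc and $\|\cdot\|_{HS}$ is the Hilbert--Schmidt norm. Positive constants $c,C$ may depend on the parameters fixed in a given argument, but never on $n$, and need not be the same at each occurrence. The matrix inequalities we use can be found in \cite{Bh}.

\section{Toeplitz matrices with isolated peaks of the symbol\label{sec_det}}

Let $N=2n$ and $e(x)=e^{2\pi ix}$. For $j,l\in\Z_N$ we denote by $|j-l|$ the cyclic distance. Let $\Phi$ be the $n\times N$ matrix with columns
\begin{displaymath}
\phi_j=N^{-1/2}\big(e(js/N)\big)_{0\le s<n},\qquad j\in\Z_N.
\end{displaymath}
Then $\Phi\Phi^*=I$, so $P=\Phi^*\Phi$ is an orthogonal projection. Summing a geometric series, we get
\begin{equation}\label{Pdecay}
|P_{jl}|\le\frac1{2|j-l|},\qquad j\ne l.
\end{equation}
With a vector $d\in\C^{\Z_N}$, called the symbol, we associate the Toeplitz matrix
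\begin{displaymath}
T(d)=\Phi\,{\rm diag}(d)\,\Phi^*=\sum_jd_j\phi_j\phi_j^*.
\end{displaymath}
Clearly $\|T(d)\|\le\|d\|_\infty$. A cyclic shift of $d$ conjugates $T(d)$ by a diagonal unitary matrix.

For $J\subset\Z_N$ we put $d_J=d\mathbf 1_J$. We write $D_J$ for the $J\times J$ diagonal matrix with entries $d_j$, and $\Phi_J$ for the matrix with columns $\phi_j$, $j\in J$. The \emph{$W$-clusters} of a set $S\subset\Z_N$ are the connected components of the graph on $S$ which joins points at distance at most $W$.

\paragraph{}
The first two lemmas are versions of estimates from \cite{SV}. We prove them in the form needed below.

\begin{lemma}\label{one_cluster}
\begin{itemize}
\item[(a)] Uniformly in $d$ and in sets $J$ of diameter at most $\sqrt n$,
\begin{displaymath}
\|T(d_J)\|\le(1+o(1))\frac K{\sqrt2}\|d_J\|_2.
\end{displaymath}
\item[(b)] For every $\varepsilon>0$ there are an integer $b$ and a nonnegative vector $w$, supported on $[-b,b]$, such that $\|w\|_2=1$ and $\|T(w)\|\ge(1-\varepsilon)K/\sqrt2$ for all large $n$.
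\end{itemize}
\end{lemma}

\begin{proof}
Let $f\in L_2[0,1]$ and $\hat f(\xi)=\int f(x)e(-\xi x)dx$. Parseval's identity for $f*f$ on $[0,2]$ reads
\begin{equation}\label{parseval}
\sum_{j\in\Z}|\hat f(j/2)|^4=2\|f*f\|_2^2.
\end{equation}

(a) After a shift, $J\subset[-\sqrt n,\sqrt n]$. For a unit vector $v\in\C^n$, let $f$ be equal to $\sqrt nv_s$ on $[s/n,(s+1)/n)$. Then $\|f\|_2=1$ and
\begin{displaymath}
|\hat f(j/2)|=\sqrt2\,|\phi_j^*v|\,\Big|\frac{\sin(\pi j/N)}{\pi j/N}\Big|.
\end{displaymath}
By (\ref{defK}) and (\ref{parseval}), $\sum_{j\in J}|\phi_j^*v|^4\le(1+o(1))K^2/2$. It remains to apply H\"older's inequality with exponents $2,4,4$ to $\sum_{j\in J}d_j(u^*\phi_j)(\phi_j^*v)$, for unit vectors $u,v$.

(b) By (\ref{defK}) and (\ref{parseval}) there are a continuous $f$ with $\|f\|_2=1$ and an integer $b$ such that
\begin{displaymath}
L=\Big(\sum_{|j|\le b}|\hat f(j/2)|^4\Big)^{1/2}>(1-\varepsilon)\sqrt2K.
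\end{displaymath}
Put $w_j=|\hat f(j/2)|^2/L$ for $|j|\le b$, and $v_s=f(s/n)/\sqrt n$. Then $\|v\|_2\to1$ and $\phi_j^*v\to\hat f(j/2)/\sqrt2$, so $v^*T(w)v\to L/2$.
\end{proof}

\begin{lemma}\label{many_clusters}
Let $W\ge1$ and suppose that every $W$-cluster of $S$ has at most $m$ points. Then
\begin{displaymath}
\|T(d_S)\|\le\max_J\|T(d_J)\|+2\|d\|_\infty\sqrt{m(1+\log N)/W},
\end{displaymath}
where $J$ runs over the clusters.
\end{lemma}

\begin{proof}
Let $M=\Phi_S^*\Phi_S$ and let $M_0$ be its block diagonal part with respect to the clusters. Both are positive semidefinite contractions. By the polar decomposition,
\begin{displaymath}
\|T(d_S)\|=\|M^{1/2}D_SM^{1/2}\|,\qquad\max_J\|T(d_J)\|=\|M_0^{1/2}D_SM_0^{1/2}\|.
\end{displaymath}
At most $2m$ points of $S$ have their distance from a given point in $(kW,(k+1)W]$. By (\ref{Pdecay}), the absolute row sums of the Hermitian matrix $M-M_0$, and hence its norm, are at most $m(1+\log N)/W$. Finally, $\|M^{1/2}-M_0^{1/2}\|\le\|M-M_0\|^{1/2}$.
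\end{proof}

The next lemma says that a small symbol couples distant frequencies only weakly. It is proved by conjugating with a weight, as in the method of Combes and Thomas \cite{CT}. Because (\ref{Pdecay}) decays slowly, the weight is a small power of the distance.

\begin{lemma}\label{decay}
If $\|d\|_\infty\le\tau$ and $|z|\ge14\tau>0$, then for all $j\in\Z_N$ and $W\ge1$,
\begin{displaymath}
\sum_{l\colon|l-j|>W}\big|\phi_l^*(z-T(d))^{-1}\phi_j\big|^2\le\tau^{-2}W^{-1/2}.
\end{displaymath}
\end{lemma}

\begin{proof}
Let $\Omega$ be the diagonal matrix with entries $(1+|l-j|)^{1/4}$, $l\in\Z_N$. For $l,k\in\Z_N$ put $s=1+|l-j|$ and $t=1+|k-j|$, so that $|l-k|\ge|s-t|$. The $(l,k)$ entry of $\Omega P\Omega^{-1}-P$ vanishes if $s=t$. Otherwise its modulus is at most
\begin{displaymath}
\frac{|s^{1/4}-t^{1/4}|}{2t^{1/4}|s-t|}\le\frac12\psi(s,t),\qquad\psi(s,t)=t^{-1/4}\max(s,t)^{-3/4}.
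\end{displaymath}
Each value of $s$ or $t$ is taken at most twice, and
\begin{displaymath}
\sum_{t\ge1}\psi(s,t)t^{-1/2}\le6s^{-1/2},\qquad\sum_{s\ge1}\psi(s,t)s^{-1/2}\le6t^{-1/2}.
\end{displaymath}
The Schur test thus gives $\|\Omega P\Omega^{-1}\|\le7$. With $D={\rm diag}(d)$ we have
\begin{displaymath}
\Gamma:=\Phi^*(z-T(d))^{-1}\Phi=\sum_{k\ge0}z^{-k-1}P(DP)^k.
\end{displaymath}
Since $\Omega$ commutes with $D$, it follows that $\|\Omega\Gamma\Omega^{-1}\|\le14/|z|\le1/\tau$. Applying this matrix to the $j$-th basis vector, we obtain $\sum_l(1+|l-j|)^{1/2}|\Gamma_{lj}|^2\le\tau^{-2}$.
\end{proof}

We can now compare the eigenvalues of $T(d)$ with those of the matrices in which only one cluster of large values is kept. Integrals over subsets of $\C$ are taken with respect to area. Put
\begin{displaymath}
\mathcal L(d)=\Big(\int_{|z|\le2}\log_+^2\|(z-T(d))^{-1}\|\,dz\Big)^{1/2}.
\end{displaymath}

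\begin{theorem}\label{comparison}
Let $m\ge1$, $0<r\le\tau$ and $30\tau\le|z_0|\le1$. There are an integer $q=q(\tau,m)\ge1$ and a constant $C=C(\tau,m,r)$ with the following property.

Let $W\ge1$ and $\|d\|_\infty\le9$, and suppose that every $W$-cluster of $S=\{j\colon|d_j|>\tau\}$ has at most $m$ points. Let $H$ be a union of clusters such that $h=|H|\ge1$ and
\begin{equation}\label{cold}
\|T(d_{H^c})\|\le|z_0|-3r.
\end{equation}
Denote by $\ell$ the number of clusters $J\subset H$ for which $T(d_{S^c\cup J})$ has an eigenvalue in $B(z_0,r)$, and by $\nu$ the number of eigenvalues of $T(d)$ in $B(z_0,2r)$. Then
\begin{itemize}
\item[(a)] $\nu\ge\ell$, provided that $Ch^{q+1}\le W^{1/4}$,
\item[(b)] $\nu\ge\ell-ChW^{-1/(8q)}(\log N+\mathcal L(d))$.
\end{itemize}
\end{theorem}

It will be essential that $q$ does not depend on $r$. Part (b) uses the logarithmic potential, as in Girko's Hermitization (see \cite{BC}).

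\begin{proof}
Let $B=B(z_0,2r)$, and note that $28\tau\le|z|\le2$ on $B$. Put
\begin{displaymath}
G=(z-T(d_{H^c}))^{-1},\qquad G_0=(z-T(d_{S^c}))^{-1}.
\end{displaymath}
By (\ref{cold}), $G$ is holomorphic on $B$ with $\|G\|\le1/r$, while $G_0$ is holomorphic for $|z|>\tau$. Define
\begin{displaymath}
F=I-D_H\Phi_H^*G\Phi_H,\qquad F_J=I-D_J\Phi_J^*G_0\Phi_J,\qquad F_0=\bigoplus_{J\subset H}F_J.
\end{displaymath}
The identity $\det(I-UV)=\det(I-VU)$ gives
\begin{displaymath}
\det F=\frac{\det(z-T(d))}{\det(z-T(d_{H^c}))},\qquad
\det F_J=\frac{\det(z-T(d_{S^c\cup J}))}{\det(z-T(d_{S^c}))}.
\end{displaymath}
So $\det F$ has $\nu$ zeros in $B$, and $\det F_0$ has at least $\ell$ zeros in $B(z_0,r)$.

\paragraph{}
We first show that on $B$,
\begin{equation}\label{FF0}
\|F-F_0\|_{HS}\le C\sqrt h\,W^{-1/4}.
\end{equation}
Let $j$ belong to a cluster $J\subset H$. All points of $S\setminus J$ are farther than $W$ from $j$, so by Lemma \ref{decay} the vector $(\phi_l^*G_0\phi_j)_{l\in S\setminus J}$ has norm at most $\tau^{-1}W^{-1/4}$. Since $G-G_0=G\,T(d_{S\setminus H})\,G_0$, this also gives $\|(G-G_0)\phi_j\|_2\le9r^{-1}\tau^{-1}W^{-1/4}$. Hence the $j$-th column of $F-F_0$ has norm at most $CW^{-1/4}$, and (\ref{FF0}) follows.

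\paragraph{}
Let $\Lambda_J$ be the multiset of zeros of $\det F_J$ in $\{|z|\ge21\tau\}$. We claim that for some $q=q(\tau,m)$,
\begin{equation}\label{FJ}
|\Lambda_J|\le q,\qquad\|F_J(z)^{-1}\|\le C\min\big(1,\dist(z,\Lambda_J)\big)^{-q},\quad z\in B\setminus\Lambda_J.
\end{equation}
For $|z|\ge14\tau$ we have $\|F_J\|\le2/\tau$. The function $g(\zeta)=\det F_J(14\tau/\zeta)$ is therefore holomorphic in the unit disc, with $g(0)=1$ and $|g|\le M:=(2/\tau)^m$. Let $\zeta_1,\ldots,\zeta_k$ be its zeros in $\{|\zeta|\le2/3\}$. They correspond to the points $z_i=14\tau/\zeta_i$ of $\Lambda_J$. Dividing $g$ by the Blaschke product with these zeros, we get a function $g_1$ with $|g_1|\le M$ and $|g_1(0)|\ge(3/2)^k$. Thus
\begin{displaymath}
k\le q:=\lceil\log M/\log(3/2)\rceil.
\end{displaymath}
The function $\log(M/|g_1|)$ is nonnegative and harmonic in $\{|\zeta|<2/3\}$, so by Harnack's inequality $|g_1|\ge M^{-6}$ on $\{|\zeta|\le1/2\}$. If $z\in B$ and $\zeta=14\tau/z$, then $|\zeta|\le1/2$ and the $i$-th Blaschke factor has modulus at least
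\begin{displaymath}
\frac{|\zeta-\zeta_i|}2=\frac{7\tau|z-z_i|}{|z||z_i|}\ge\tau\min(1,|z-z_i|).
\end{displaymath}
Since $\|F_J^{-1}\|\le M/|\det F_J|$, this proves (\ref{FJ}). Below, $\Lambda$ is the union of the $\Lambda_J$ over $J\subset H$, so $|\Lambda|\le qh$.

\paragraph{}
To prove (a), choose a circle with center $z_0$ and radius in $(r,2r)$ whose distance from $\Lambda$ is at least $r/(2qh+2)$. On this circle, by (\ref{FF0}) and (\ref{FJ}),
\begin{displaymath}
\|F_0^{-1}\|\,\|F-F_0\|\le C'h^{q+1}W^{-1/4}<1,
\end{displaymath}
if the constant in (a) is large enough. The matrices $F_0+s(F-F_0)$, $s\in[0,1]$, are then invertible on the circle. By the argument principle, $\det F$ and $\det F_0$ have equally many zeros inside it.

\paragraph{}
To prove (b), take a smooth function $0\le\chi\le1$, compactly supported in $B$ and equal to $1$ on $B(z_0,r)$. For a holomorphic function $f\not\equiv0$, the sum of $\chi$ over the zeros of $f$ equals $(2\pi)^{-1}\int\Delta\chi\,\log|f|$. Let $s_i$ and $s_i^0$ be the singular values of $F$ and $F_0$, in decreasing order. Then
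\begin{equation}\label{girko}
\ell-\nu\le C\int_B\sum_{i=1}^h|\log s_i-\log s_i^0|\,dz.
\end{equation}
By Mirsky's inequality and (\ref{FF0}),
\begin{equation}\label{mirsky}
\sum_i(s_i-s_i^0)^2\le\|F-F_0\|_{HS}^2\le ChW^{-1/2}.
\end{equation}
Put $\delta=W^{-1/8}$ and call $i$ small if $\min(s_i,s_i^0)\le\delta$. The other indices contribute at most $\delta^{-1}\sum_i|s_i-s_i^0|\le ChW^{-1/8}$ to the integrand in (\ref{girko}).

Let $k(z)\le h$ be the number of small indices. By (\ref{mirsky}),
\begin{displaymath}
k(z)\le|\{i\colon s_i^0\le2\delta\}|+ChW^{-1/4}.
\end{displaymath}
By (\ref{FJ}), a block $F_J$ has a singular value not exceeding $2\delta$ only on a subset of $B$ of area at most $C\delta^{2/q}$. Consequently
\begin{equation}\label{ksquare}
\int_Bk(z)^2dz\le h\int_Bk(z)\,dz\le Ch^2W^{-1/(4q)}.
\end{equation}
As $\|F\|,\|F_0\|\le C$, each small index contributes at most
\begin{displaymath}
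\Theta(z)=C+\log_+\|F^{-1}\|+\log_+\|F_0^{-1}\|.
\end{displaymath}
The resolvent identity shows that $F^{-1}=I+D_H\Phi_H^*(z-T(d))^{-1}\Phi_H$. Moreover, the set $\{\dist(z,\Lambda)<e^{-x}\}$ has area at most $\pi qNe^{-2x}$. Together with (\ref{FJ}), these two facts give $\|\Theta\|_{L_2(B)}\le C(\log N+\mathcal L(d))$. Part (b) now follows from (\ref{girko}), (\ref{ksquare}) and the Cauchy--Schwarz inequality.
\end{proof}

To apply the theorem we need a shape of a peak which produces an eigenvalue near a prescribed point.

\begin{cor}\label{profile}
Let $m,r,\tau,z_0$ be as in Theorem \ref{comparison}. There are $\varepsilon\in(0,\tau)$, an integer $b$ and a vector $w$ supported on $[-b,b]$, with
\begin{displaymath}
\|w\|_2=\sqrt2|z_0|/K,\qquad\|w\|_\infty>2\tau,
\end{displaymath}
such that the following holds for every $\gamma\in(0,1/2)$ and all large $n$. If $\|d\|_\infty\le9$, at most $m$ coordinates of $d$ exceed $\tau$ in modulus, and for some $j$
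\begin{equation}\label{peak}
|d_{j+l}-w_l|\le\varepsilon\quad\text{for all }|l|\le n^\gamma,
\end{equation}
then $T(d)$ has an eigenvalue in $B(z_0,r)$.
\end{cor}

\begin{proof}
Let $w$ be the vector from Lemma \ref{one_cluster}(b) with accuracy $r/8$, multiplied by $\sqrt2z_0/K$. Then $T(w)$ is a multiple of a positive semidefinite matrix of rank at most $2b+1$. By the two parts of that lemma, for large $n$ it has an eigenvalue in $B(z_0,r/4)$. In particular $\|w\|_\infty\ge\|T(w)\|>2\tau$. Put $\varepsilon=r/(20(b+1))$.

We may assume that $j=0$. Let $S=\{l\colon|d_l|>\tau\}$. By (\ref{peak}), the set $J_0=S\cap[-b,b]$ is nonempty and is an $(n^\gamma/2)$-cluster of $S$. We apply Theorem \ref{comparison}(a) with $H=S$, $W=n^\gamma/2$ and $r/2$ in place of $r$. Since $h\le m$, it suffices to show that $T(d_{S^c\cup J_0})$ has an eigenvalue in $B(z_0,r/2)$.

Write $d_{S^c\cup J_0}=w+d^{(1)}+d^{(2)}$, where $\|d^{(1)}\|_\infty\le\varepsilon$, $\|d^{(2)}\|_\infty\le\tau$ and $d^{(2)}$ vanishes on $[-n^\gamma,n^\gamma]$. By (\ref{Pdecay}), the products $T(w)T(d^{(2)})$ and $T(d^{(2)})T(w)$ have norm $O(n^{-\gamma/2})$. Let $\Pi$ be the spectral projection of $T(w)$ for the eigenvalues of modulus greater than $\tau$. Since $\Pi=ZT(w)=T(w)Z$ for some $Z$ with $\|Z\|\le1/\tau$, the same bound holds for $\Pi T(d^{(2)})$ and $T(d^{(2)})\Pi$. Hence $T(d_{S^c\cup J_0})$ is within $\varepsilon+o(1)$ of
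\begin{displaymath}
A=T(w)+(I-\Pi)T(d^{(2)})(I-\Pi).
\end{displaymath}

The matrix $A$ is an orthogonal sum of two blocks. One has norm at most $2\tau$. The other is normal and has at most $2b+1$ eigenvalues, including one in $B(z_0,r/4)$. So on some circle with center $z_0$ and radius in $(r/4,r/2)$ we have $\|(z-A)^{-1}\|\le16(b+1)/r=4/(5\varepsilon)$. A perturbation of norm $\varepsilon+o(1)$ does not change the number of eigenvalues inside this circle.
\end{proof}

\section{Non-symmetric random Toeplitz matrices\label{sec_random}}

For a sequence $x=(x_k)$ define
\begin{equation}\label{symbol}
d_j(x)=\frac1{a_n}\sum_{-n<k\le n}x_ke(-jk/N),\qquad j\in\Z_N.
\end{equation}
From now on $d=d(X)$. Then $T(d)=T_n/a_n$ and $d_{-j}=\overline{d_j}$. We say that a property holds \emph{eventually} if, with probability one, it holds for all large $n$.

\subsection{Peaks of the symbol}

We begin with a uniform bound, which also serves to truncate the entries. As in \cite{A}, two moments suffice because a subgaussian estimate is applied with the random variance $\sum_kY_k^2$. We use the exponential inequality for self-normalized sums, cf.\ \cite{BT}.

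\begin{lemma}\label{sup}
If $(Y_k)$ are i.i.d.\ real variables with $\E Y_0=0$ and $\E Y_0^2\le\sigma^2$, $\sigma>0$, then eventually $\|d(Y)\|_\infty\le9\sigma$.
\end{lemma}

\begin{proof}
Since $e^{x-x^2/2}\le1+x+x^2/2$, for real $|c_k|\le1$ and $\lambda>0$ we have
\begin{displaymath}
\E\exp\Big(\lambda\sum_kc_kY_k-\frac{\lambda^2}2\sum_kY_k^2\Big)\le e^{\lambda^2N\sigma^2/2},
\end{displaymath}
with sums over $-n<k\le n$. Markov's inequality with the optimal $\lambda$ gives
\begin{displaymath}
\p\Big(\sum_kc_kY_k\ge6\sigma a_n,\ \sum_kY_k^2\le2N\sigma^2\Big)\le e^{-6a_n^2/N}=n^{-3}.
\end{displaymath}
Apply this to the real and imaginary parts of $\pm a_nd_j(Y)$, $j\in\Z_N$. By the strong law of large numbers, eventually $\sum_kY_k^2\le2N\sigma^2$. The Borel--Cantelli lemma then yields $\|d(Y)\|_\infty\le6\sqrt2\sigma$.
\end{proof}

In particular, eventually $\|d\|_\infty\le9$. By truncating, centering and normalizing $X_k$ we get bounded i.i.d.\ variables $\xi_k$ with mean zero and variance one, for which $\E(X_0-\xi_0)^2$ is as small as we wish. We write $d'=d(\xi)$. By Lemma \ref{sup}, for any given $\eta>0$ the truncation can be chosen so that eventually
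\begin{equation}\label{trunc}
\|d-d'\|_\infty\le\eta.
\end{equation}

Let $c$ be a vector supported on $J\subset\Z_N$, and write $\re\sum_j\bar c_jd_j'=\sum_k\theta_k\xi_k$. Orthogonality of characters gives
\begin{equation}\label{variance}
\sum_k\theta_k^2=\frac{\|c\|_2^2+\re\sum_jc_jc_{-j}}{\log n},\qquad
\max_k|\theta_k|\le\frac{|J|^{1/2}\|c\|_2}{a_n}.
\end{equation}
The first quantity is at most $2\|c\|_2^2/\log n$, and it equals $\|c\|_2^2/\log n$ if $J\subset[1,n-1]$. Applying Bernstein's inequality to the vectors $c$ from a fine net in the unit sphere of $\C^J$, we get for fixed $y>0$, uniformly over sets $J$ of bounded cardinality,
\begin{equation}\label{tail}
\p(\|d_J'\|_2\ge y)\le
\begin{cases}
n^{-y^2/2+o(1)}&\text{if }J\subset[1,n-1],\\
n^{-y^2/4+o(1)}&\text{in general.}
\end{cases}
\end{equation}

\begin{lemma}\label{few}
Let $m\ge1$ be an integer and $\beta\in(0,1/2)$. Call a set $J\subset\Z_N$ admissible if it has at most $m$ points and diameter at most $mn^\beta$.
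\begin{itemize}
\item[(a)] If $m\ge100/\tau^2$ and $\beta\le\tau^2/32$, then eventually all $n^\beta$-clusters of $\{j\colon|d_j|>\tau\}$ are admissible.
\item[(b)] If $0<y<\sqrt2$, then eventually every family of disjoint admissible sets with $\|d_J\|_2\ge y$ has at most $n^{1-y^2/2+m\beta}$ members.
\item[(c)] If $m\beta<1/2$, $y>\sqrt{2+2m\beta}$ and $\theta>1$, then almost surely, for all large $n$ of the form $\lceil\theta^k\rceil$, every admissible set satisfies $\|d_J\|_2<y$.
\end{itemize}
\end{lemma}

\begin{proof}
There are at most $Cn^{1+(m-1)\beta}$ admissible sets. Those contained neither in $[1,n-1]$ nor in its mirror image lie within distance $2mn^\beta$ of $0$ or $n$. We call them boundary sets. There are at most $Cn^{m\beta}$ of them, and at most $Cn^\beta$ in any disjoint family.

(a) Take $\eta=\tau/2$ in (\ref{trunc}). A cluster which is not admissible has more than $m$ points, so it contains a connected set $J$ of exactly $m$ points. This set is admissible and $\|d_J'\|_2^2\ge m\tau^2/4$. By (\ref{tail}), the probability that such a set exists is at most $n^{1+m\beta-m\tau^2/16+o(1)}\le n^{-2}$.

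(b) Choose $0<y'<y$ with $y'^2>y^2-\beta/2$, and take $\eta=(y-y')/\sqrt m$. Let $\nu$ be the largest number of disjoint admissible subsets of $[1,n-1]$ with $\|d_J'\|_2\ge y'$, and put $\nu_0=\lceil n^{1-y^2/2+m\beta}/3\rceil$. For fixed $k$ we apply (\ref{tail}) to unions of $k$ disjoint admissible sets. This gives, for large $n$,
\begin{displaymath}
\p(\nu\ge\nu_0)\le\binom{\nu_0}k^{-1}\big(Cn^{1+(m-1)\beta}\big)^kn^{-ky'^2/2+o(1)}\le n^{-k\beta/2},
\end{displaymath}
which is summable if $k$ is large. By symmetry, eventually the families in question have at most $2\nu_0+Cn^\beta\le n^{1-y^2/2+m\beta}$ members.

(c) Choose $y'\in(\sqrt{2+2m\beta},y)$ and $\eta$ as in (b). The probability that some admissible set has $\|d_J'\|_2\ge y'$ is at most
\begin{displaymath}
n^{1+m\beta-y'^2/2+o(1)}+n^{m\beta-y'^2/4+o(1)}\le n^{-c},
\end{displaymath}
where the second term comes from the boundary sets. This is summable along $n=\lceil\theta^k\rceil$.
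\end{proof}

Our first proposition gives the upper bounds and will let us verify (\ref{cold}).

\begin{prop}\label{upper}
\begin{itemize}
\item[(a)] Let $0<t<K$ and $0<\varepsilon<1$. Eventually there is a set $H_0\subset\Z_N$ with $|H_0|\le n^{1-t^2/K^2+\varepsilon}$ and the following property. If $|\tilde d_j|\le|d_j|$ for all $j$ and $|\tilde d_j|\le t$ for $j\in H_0$, then $\|T(\tilde d)\|\le t+\varepsilon$.
\item[(b)] Almost surely, $\limsup_n\|T_n\|/a_n\le K$.
\end{itemize}
\end{prop}

\begin{proof}
Put $\tau=\varepsilon/2$ and $m=\lceil100/\tau^2\rceil$, and choose $0<\beta\le\tau^2/32$ with $m\beta<\varepsilon/2$. By Lemma \ref{few}(a), eventually the $n^\beta$-clusters of $S=\{j\colon|d_j|>\tau\}$ are admissible. If $|\tilde d_j|\le|d_j|$ for all $j$, Lemma \ref{many_clusters} then gives
\begin{equation}\label{split}
\|T(\tilde d)\|\le\varepsilon/2+\max_J\|T(\tilde d_J)\|+o(1),
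\end{equation}
with the maximum over the clusters.

(a) Let $H_0$ be the union of the clusters with $\|d_J\|_2\ge\sqrt2t/K$. Lemma \ref{few}(b) gives the bound on $|H_0|$. For these clusters $\|T(\tilde d_J)\|\le\|\tilde d_J\|_\infty\le t$. For the others $\|T(\tilde d_J)\|\le t+o(1)$, by Lemma \ref{one_cluster}(a).

(b) Apply Lemma \ref{few}(c) with $y=\sqrt{2+2\varepsilon}$. By (\ref{split}) and Lemma \ref{one_cluster}(a), almost surely $\|T_n\|/a_n\le K\sqrt{1+\varepsilon}+\varepsilon$ for all large $n=\lceil\theta^k\rceil$. Since $\|T_n\|$ is nondecreasing in $n$, the upper limit over all $n$ is at most $\sqrt\theta$ times this bound. Let $\varepsilon\to0$ and $\theta\to1$.
\end{proof}

The second proposition shows that every shape with $\ell_2$ norm below $\sqrt2$ appears many times in the symbol. We will use two classical inequalities.

The first is Kolmogorov's converse exponential inequality \cite[Lemma 8.1]{LT}. If $Y$ is a sum of independent centered variables, each bounded by $a$, and $\E Y^2=v$, then
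\begin{equation}\label{kolmogorov}
\p(Y>s)\ge\exp\big(-(1+o(1))s^2/(2v)\big)\quad\text{as }s/\sqrt v\to\infty,\ sa/v\to0.
\end{equation}
The second is Talagrand's inequality \cite{T}, see \cite[Corollary 4.10]{L}. If $\Psi$ is a convex $L$-Lipschitz function of independent variables bounded by $M$, then
\begin{equation}\label{talagrand}
\p(|\Psi-{\rm Med}\,\Psi|\ge s)\le4\exp\big(-s^2/(16M^2L^2)\big).
\end{equation}

\begin{prop}\label{many}
Let $w$ be supported on $[-b,b]$, with $y=\|w\|_2\in(0,\sqrt2)$. For every $\varepsilon>0$ there is $\gamma\in(0,1/2)$ such that eventually at least $\frac14n^{1-y^2/2}$ indices $j$ satisfy (\ref{peak}).
\end{prop}

\begin{proof}
Take $\eta=\varepsilon/2$ in (\ref{trunc}). Fix $\delta\in(0,y)$ with $y+\delta<\sqrt2$ and $12y\delta+\delta^2\le\varepsilon^2/4$. For $n/4\le j\le3n/4$ let
\begin{displaymath}
Y_j=\frac1y\re\sum_l\bar w_ld_{j+l}',
\end{displaymath}
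and put
\begin{displaymath}
R=\lceil n^{1-y^2/2}\rceil,\qquad\Psi=\max_{|A|=R}\frac1R\sum_{j\in A}Y_j.
\end{displaymath}

By (\ref{variance}) and (\ref{kolmogorov}), $\p(Y_j>y-\delta)\ge n^{-(y-\delta)^2/2-o(1)}$, uniformly in $j$. For large $n$, the number of indices with $Y_j>y-\delta$ therefore has expectation at least $2R$. This number never exceeds $n$, so
\begin{equation}\label{first_moment}
\p(\Psi\ge y-\delta)\ge R/n\ge1/n.
\end{equation}

The variable $\Psi$ is a maximum of linear forms in $(\xi_k)$. They correspond to the vectors $c=(Ry)^{-1}\mathbf 1_A*w$, which satisfy $\|c\|_2^2\le(2b+1)/R$. By (\ref{variance}), $\Psi$ is Lipschitz with constant $C(R\log n)^{-1/2}$, and (\ref{talagrand}) gives
\begin{displaymath}
\p(|\Psi-{\rm Med}\,\Psi|\ge\delta)\le4n^{-cR}.
\end{displaymath}
Comparing this with (\ref{first_moment}), we see that ${\rm Med}\,\Psi\ge y-2\delta$ for large $n$. Hence eventually
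\begin{equation}\label{Psi}
\Psi\ge y-3\delta.
\end{equation}

Put $m=2b+2$ and choose $\gamma\in(0,1/2)$ with $(m+1)\gamma<y\delta$. Call $j$ exceptional if $\|d_J'\|_2\ge y+\delta$ for one of the sets
\begin{displaymath}
J=[j-b,j+b]\cup\{j+l\},\qquad|l|\le n^\gamma.
\end{displaymath}
These sets are admissible for the parameters $m,\gamma$, and sets belonging to indices more than $2n^\gamma$ apart are disjoint. By Lemma \ref{few}(b) for the sequence $(\xi_k)$, eventually the number of exceptional indices is at most
\begin{displaymath}
Cn^\gamma\cdot n^{1-(y+\delta)^2/2+m\gamma}=o(R).
\end{displaymath}

The other indices have $Y_j<y+\delta$, and by Lemma \ref{sup} eventually all $Y_j$ are at most $9\sqrt{2b+1}$. If fewer than $R/4$ non-exceptional indices had $Y_j\ge y-5\delta$, we would get
\begin{displaymath}
\Psi\le\tfrac14(y+\delta)+\tfrac34(y-5\delta)+o(1)=y-\tfrac72\delta+o(1),
\end{displaymath}
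contradicting (\ref{Psi}). So there are at least $R/4$ such indices. For each of them, and for $l$ and $J$ as above,
\begin{displaymath}
|d_{j+l}'-w_l|^2\le\|d_J'\|_2^2-2yY_j+y^2\le12y\delta+\delta^2\le\varepsilon^2/4.
\end{displaymath}
Together with (\ref{trunc}) this gives (\ref{peak}).
\end{proof}

\subsection{Almost sure behaviour of the eigenvalues}

\subsubsection{The finite variance case. The spectral radius\label{sec_general}}

\begin{theorem}\label{edge}
There is an absolute constant $\kappa\in(0,K)$ such that the following holds. Let $(X_k)_{k\in\Z}$ be i.i.d.\ real variables with $\E X_0=0$ and $\E X_0^2=1$. Then almost surely, for every open set $U\subset\C$ with $u=\inf_{z\in U}|z|\in[\kappa,K)$,
\begin{displaymath}
\lim_{n\to\infty}\frac{\log\mathcal N_n(U)}{\log n}=1-\frac{u^2}{K^2}.
\end{displaymath}
\end{theorem}

\begin{proof}
We start with the upper bound, which holds for all $u\in(0,K)$. Let $0<\varepsilon<u/2$, and let $H_0$ be given by Proposition \ref{upper}(a) with $t=u-2\varepsilon$. The matrix $T(d_{H_0})$ has rank at most $h_0=|H_0|$, and $\|T(d_{H_0^c})\|\le u-\varepsilon$. So at most $h_0$ singular values of $T(d)$ exceed $u-\varepsilon$, and none exceeds $9$. If $k>h_0$ eigenvalues have modulus at least $u$, then Weyl's product inequality gives
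\begin{displaymath}
u^k\le9^{h_0}(u-\varepsilon)^{k-h_0},
\end{displaymath}
whence $k\le Ch_0$. As $\varepsilon$ is arbitrary, almost surely at most $n^{1-u^2/K^2+o(1)}$ eigenvalues have modulus at least $u$. By monotonicity this holds for all $u$ simultaneously.

\paragraph{}
For the lower bound, fix $z_0$ with $0<|z_0|<K$ and put $\alpha=1-|z_0|^2/K^2$. Let
\begin{displaymath}
\tau=\frac{\min(|z_0|,1/2)}{30},\qquad m=\lceil100/\tau^2\rceil,\qquad\beta=\tau^2/32,\qquad W=n^\beta,
\end{displaymath}
and let $q=q(\tau,m)$ be as in Theorem \ref{comparison}. Consider any $r\in(0,\tau]$ with
\begin{equation}\label{small_r}
12r<\frac\beta{16(q+1)}.
\end{equation}
All the statements below hold eventually. By Lemma \ref{few}(a), the $W$-clusters of $S=\{j\colon|d_j|>\tau\}$ have at most $m$ points.

Take $w$, $b$ and $\varepsilon$ from Corollary \ref{profile}. Since $1-\|w\|_2^2/2=\alpha$, Proposition \ref{many} lets us select $\lceil n^\alpha/4\rceil$ indices $j$ satisfying (\ref{peak}) for some fixed $\gamma$. For each of them, the set $S\cap[j-n^\gamma,j+n^\gamma]$ is nonempty and contained in $[j-b,j+b]$. It therefore lies in a single $W$-cluster $J$. The symbol $d_{S^c\cup J}$ agrees with $d$ on $[j-n^\gamma,j+n^\gamma]$ and has at most $m$ coordinates exceeding $\tau$. By Corollary \ref{profile}, $T(d_{S^c\cup J})$ has an eigenvalue in $B(z_0,r)$. A cluster arises from at most $m(2b+1)$ indices, so we obtain at least $cn^\alpha$ distinct clusters.

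Now apply Proposition \ref{upper}(a) with $t=|z_0|-4r$ and with $r$ in place of $\varepsilon$. As $K>0.8$, we have $|H_0|\le n^{\alpha+11r}$. Let $H$ be the union of the clusters just obtained and of all $W$-clusters which meet $H_0$. On $H_0$ the symbol $d_{H^c}$ is bounded by $\tau\le t$, so (\ref{cold}) holds. Thus Theorem \ref{comparison} applies, with
\begin{equation}\label{lh}
\ell\ge cn^\alpha,\qquad h\le n^{\alpha+12r}.
\end{equation}

For $|z_0|\ge1/2$ the numbers $\tau,m,\beta,q$ are absolute constants. With these values, choose $\kappa\in(1/2,K)$ so that
\begin{displaymath}
1-\frac{\kappa^2}{K^2}\le\frac\beta{8(q+1)}.
\end{displaymath}
If $|z_0|\ge\kappa$, then (\ref{small_r}) and (\ref{lh}) give $h^{q+1}\le n^{3\beta/16}=o(W^{1/4})$. By Theorem \ref{comparison}(a), eventually
\begin{equation}\label{lower}
\mathcal N_n(B(z_0,2r))\ge cn^{1-|z_0|^2/K^2}.
\end{equation}
Almost surely this holds for all $z_0$ in a countable dense subset of $\{\kappa\le|z|<K\}$ and all small rational $r$. The set $U$ contains such discs with $|z_0|$ arbitrarily close to $u$, which finishes the proof.
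\end{proof}

\begin{cor}\label{radius}
If $(X_k)_{k\in\Z}$ are i.i.d.\ real variables with $\E X_0=0$ and $\E X_0^2=1$, then
\begin{displaymath}
\lim_{n\to\infty}\frac{\rho(T_n)}{\sqrt{n\log n}}=\lim_{n\to\infty}\frac{\|T_n\|}{\sqrt{n\log n}}=K\quad{\rm a.s.}
\end{displaymath}
Moreover, almost surely every point of the circle $\{|z|=K\}$ is a limit of eigenvalues of $T_n/a_n$. In particular, the largest real part of an eigenvalue of $T_n$ is asymptotic to $K\sqrt{n\log n}$.
\end{cor}

\begin{proof}
By Theorem \ref{edge}, almost surely every small disc centered on this circle contains an eigenvalue of $T_n/a_n$ for all large $n$. Combine this with $\rho(T_n)\le\|T_n\|$ and Proposition \ref{upper}(b).
\end{proof}

\paragraph{Remark}
The two limits in Corollary \ref{radius} cannot both be finite unless $X_0$ is centered and square integrable. Indeed, up to a multiple of the identity, $T_n+T_n^{\top}$ is the symmetric Toeplitz matrix generated by the variables $X_k+X_{-k}$. By \cite[Corollary 3]{A}, its norm is almost surely $O(a_n)$ only if these variables have mean zero and finite variance. The same is then true of $X_0$.

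\subsubsection{The H\"older continuous case\label{sec_holder}}

Away from the edge there are too many clusters for part (a) of Theorem \ref{comparison}. We use part (b) instead, which requires a weak bound on the resolvent. Assume that for some $C_0,\vartheta>0$,
\begin{equation}\label{holder}
\p(|X_0-x|\le\delta)\le C_0\delta^\vartheta\quad\text{for all }x\in\R,\ \delta>0.
\end{equation}

\begin{lemma}\label{resolvent}
Under (\ref{holder}), for every $\varepsilon>0$, eventually $\mathcal L(d)\le n^\varepsilon$.
\end{lemma}

\begin{proof}
Let $f\not\equiv0$ be a complex polynomial of degree at most $n$. Its logarithmic derivative is the sum of $1/(x-\zeta)$ over the roots $\zeta$, so by (\ref{holder}),
\begin{equation}\label{logder}
\p\big(|f'(X_0)|>(n/\delta)|f(X_0)|\big)\le C_0n\delta^\vartheta.
\end{equation}
This is trivially true for $f\equiv0$ as well.

Fix $z$ and let $Q(x)=\det(z-T(d(x)))$, where $x=(x_k)_{-n<k\le n}\in\C^N$. This polynomial has degree at most $n$ in each variable. Its leading coefficient in $x_0$ is a nonzero constant, so $Q(X)\ne0$ a.s. We apply (\ref{logder}), conditionally on all variables but one, to $Q$ and to its first partial derivatives. Outside an event of probability $Cn^3\delta^\vartheta$ we get, for all $k,k'$,
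\begin{displaymath}
|\partial_{x_k}Q(X)|\le(n/\delta)|Q(X)|,\qquad|\partial_{x_k}\partial_{x_{k'}}Q(X)|\le(n/\delta)^2|Q(X)|.
\end{displaymath}

The map (\ref{symbol}) is a linear change of variables in $\C^N$, under which
\begin{displaymath}
\partial_{d_j}=\frac{a_n}N\sum_ke(jk/N)\,\partial_{x_k}.
\end{displaymath}
With $\Gamma=\Phi^*(z-T(d))^{-1}\Phi$ and $j\ne l$, the determinant formula for a rank two perturbation gives
\begin{displaymath}
\partial_{d_j}Q=-Q\,\Gamma_{jj},\qquad\partial_{d_j}\partial_{d_l}Q=Q\,(\Gamma_{jj}\Gamma_{ll}-\Gamma_{jl}\Gamma_{lj}).
\end{displaymath}
Since $a_n\le n$, we obtain $|\Gamma_{jj}|\le n^2/\delta$ and $|\Gamma_{jl}\Gamma_{lj}|\le2n^4/\delta^2$.

Let $V$ be the matrix reversing the order of coordinates in $\C^n$. Every Toeplitz matrix $A$ satisfies $A^\top=VAV$, and so does its inverse. Also, $V\bar\phi_j$ is a unimodular multiple of $\phi_j$. Transposing the scalar $\Gamma_{jl}$, we conclude that $|\Gamma_{jl}|=|\Gamma_{lj}|$. Hence all entries of $\Gamma$ are bounded by $2n^2/\delta$. As $\|\Gamma\|=\|(z-T(d))^{-1}\|$, we have shown that
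\begin{displaymath}
\p\big(\|(z-T(d))^{-1}\|>4n^3/\delta\big)\le Cn^3\delta^\vartheta
\end{displaymath}
for all $z$ and $\delta>0$.

Integrating this tail bound and using Jensen's inequality and Fubini's theorem, we get $\E\mathcal L(d)^p\le C_p\log^pn$ for every $p\ge2$. Markov's inequality with a large $p$ and the Borel--Cantelli lemma complete the proof.
\end{proof}

\begin{theorem}\label{disc}
Let $(X_k)_{k\in\Z}$ be i.i.d.\ real variables with $\E X_0=0$ and $\E X_0^2=1$, satisfying (\ref{holder}). Then almost surely, for every open set $U\subset\C$ with $u=\inf_{z\in U}|z|<K$,
\begin{displaymath}
\lim_{n\to\infty}\frac{\log\mathcal N_n(U)}{\log n}=1-\frac{u^2}{K^2},
\end{displaymath}
and the spectrum of $T_n/\sqrt{n\log n}$ converges in the Hausdorff distance to $\{z\colon|z|\le K\}$.
\end{theorem}

\begin{proof}
The upper bound was obtained in the proof of Theorem \ref{edge} for $u>0$, and it is trivial for $u=0$. In the same proof we established (\ref{lh}) for every $z_0$ with $0<|z_0|<K$. By (\ref{small_r}) and Lemma \ref{resolvent}, eventually
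\begin{displaymath}
hW^{-1/(8q)}(\log N+\mathcal L(d))\le n^{\alpha-\beta/(32q)}.
\end{displaymath}
Theorem \ref{comparison}(b) now gives (\ref{lower}) for every such $z_0$, and the first assertion follows as before. It implies that any disc centered in $\{|z|\le K\}$ contains an eigenvalue for all large $n$. By compactness and Proposition \ref{upper}(b), this gives the second assertion.
\end{proof}

\paragraph{Problem}
Does Theorem \ref{disc} hold without (\ref{holder}), for example for random signs? In that generality we have proved the count only in the annulus $\kappa\le|z|<K$, and the value of $K-\kappa$ given by our proof is very small. Since (\ref{holder}) is used only in Lemma \ref{resolvent}, it would suffice to prove that $\mathcal L(d)\le n^{o(1)}$ almost surely.

\subsection{Final remarks}

The numerical radius of $T_n$ and the quantities $\|T_n^k\|^{1/k}$ lie between $\rho(T_n)$ and $\|T_n\|$. By Corollary \ref{radius}, they are all almost surely asymptotic to $K\sqrt{n\log n}$, uniformly in $k\ge1$. The reason can be seen in Lemma \ref{one_cluster}. Among peaks with a given $\ell_2$ norm, the operator norm is asymptotically maximized by peaks of constant phase, and such peaks generate normal matrices.

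If the entries have finite variance and mean $\mu\ne0$, then $T_n$ is the sum of a symmetric rank one matrix with eigenvalue $\mu n$ and a matrix of norm $O(a_n)$. In this case $\rho(T_n)/n\to|\mu|$ almost surely.

\begin{thebibliography}{99}

\bibitem{A} Adamczak R., A few remarks on the operator norm of random Toeplitz matrices. J. Theoret. Probab. 23, 85--108, 2010. Numbering as in arXiv:0803.3111.

\bibitem{BT} Bercu B., Touati A., Exponential inequalities for self-normalized martingales with applications. Ann. Appl. Probab. 18, 1848--1869, 2008.

\bibitem{Bh} Bhatia R., Matrix Analysis. Graduate Texts in Mathematics 169, Springer, New York, 1997.

\bibitem{BC} Bordenave C., Chafa\"{\i} D., Around the circular law. Probab. Surv. 9, 1--89, 2012.

\bibitem{BCG} Bordenave C., Chafa\"{\i} D., Garc\'{\i}a-Zelada D., Convergence of the spectral radius of a random matrix through its characteristic polynomial. Probab. Theory Related Fields 182, 1163--1181, 2022.

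\bibitem{BV} Bose A., Vishwakarma P., Revisiting Toeplitz and Hankel random matrices via $*$-convergence of circulant-type matrices. Preprint, arXiv:2605.16160, 2026.

\bibitem{BDJ} Bryc W., Dembo A., Jiang T., Spectral measure of large random Hankel, Markov and Toeplitz matrices. Ann. Probab. 34, 1--38, 2006.

\bibitem{CT} Combes J.M., Thomas L., Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators. Comm. Math. Phys. 34, 251--270, 1973.

\bibitem{L} Ledoux M., The Concentration of Measure Phenomenon. Mathematical Surveys and Monographs 89, American Mathematical Society, Providence, 2001.

\bibitem{LT} Ledoux M., Talagrand M., Probability in Banach Spaces. Springer, Berlin, 1991.

\bibitem{M} Meckes M., On the spectral norm of a random Toeplitz matrix. Electron. Comm. Probab. 12, 315--325, 2007.

\bibitem{O} Onatski A., Precise asymptotics for the norm of large random rectangular Toeplitz matrices. Preprint, arXiv:2509.04349, 2025.

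\bibitem{RT} Reichel L., Trefethen L.N., Eigenvalues and pseudo-eigenvalues of Toeplitz matrices. Linear Algebra Appl. 162--164, 153--185, 1992.

\bibitem{SV} Sen A., Vir\'ag B., The top eigenvalue of the random Toeplitz matrix and the sine kernel. Ann. Probab. 41, 4050--4079, 2013.

\bibitem{T} Talagrand M., Concentration of measure and isoperimetric inequalities in product spaces. Publ. Math. Inst. Hautes \'Etudes Sci. 81, 73--205, 1995.

\end{thebibliography}
\end{document}
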